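# Limit sets, measure rigidity and equidistribution for nonlinear expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ and $T$ be real-analytic expanding maps of the circle. We show that, unless they are commensurable, almost every point for any ergodic $S$-invariant measure of positive entropy is equidistributed under $T$. This remains true after any $C^1$ change of coordinates. Hence a singular measure invariant under both maps has zero entropy. These are the theorems of Host and of Rudolph and Johnson, with neither linearity nor commutativity assumed. They hold, for instance, whenever the degrees are 2 and 3, and also for an open dense set of $C^\infty$ pairs. They come from a criterion for $C^{1+\gamma}$ hyperbolic Cantor sets, stated in terms of limit sets. The criterion also shows that almost every point of the middle-third set is equidistributed under any given analytic expanding map which is not linearizable.

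## Introduction.

Choose a point at random from the middle-third set and follow it under an expanding map $T$ of the circle. If $T$ is multiplication by 3, the orbit stays in the Cantor set. If $T$ is multiplication by 2, the orbit is equidistributed [Ca], [Sc]. We want to know what happens when the set, the map, or both are nonlinear.

Behind this question is Furstenberg's principle that the small-scale structures produced by two unrelated expanding maps have nothing in common [Fu 1], [Fu 2]. One form of the principle concerns the dimension of intersections of invariant sets. A second concerns measures: a singular measure invariant under multiplication by two multiplicatively independent integers has zero entropy [R], [J]. A third, which contains the second, is Host's theorem: typical points for a measure of positive entropy in one base are normal in the other [Ho], [L 1], [HS].

Bedford and Fisher [BF], who constructed the scenery process of a hyperbolic Cantor set, pointed to nonlinear versions of the "times 2, times 3" problems as an important direction. We establish the second and third forms of the principle in that setting. Call a point **$T$-normal** if its orbit is equidistributed for the absolutely continuous invariant measure of $T$. Our main result (Theorem 7.1) is the following.

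> *Let $S$ and $T$ be real-analytic expanding maps of the circle. Exactly one of the following holds.*
>
> 1. *Some iterates of $S$ and $T$ have analytically conjugate lifts to finite covers of the circle.*
> 2. *For every ergodic $S$-invariant measure $\mu$ of positive entropy and every $C^1$ diffeomorphism $f$, the point $f(x)$ is $T$-normal for $\mu$-almost every $x$.*

### The scenery of a pair

As we zoom toward a point of the Cantor set, we can watch it from the viewpoint of both maps. In the limit we see a limit set of $S$, placed affinely in a limit coordinate of $T$. We call this placement a *curve*. The two limit coordinates are indexed by points of Sullivan's dual Cantor sets [Su 1], that is, by pasts.

The law of the placement has conditional measures in the direction of translation. These do not depend on which point of the Cantor set we go on to zoom toward. Our aim is to show that they are Lebesgue measure.

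Take two unrelated pasts leading to almost the same point. Each gives a foliation by translates of a curve, and both foliations preserve the conditional measures. If the foliations are not parallel, then going out along one and back along the other produces a small translation which preserves these measures.

For a general ergodic measure, the two pasts may give mutually singular laws for the future, so they cannot be coupled exactly. We use instead that a past carries only $o(n)$ information about the next $n$ steps.

### Summary of results

Theorem 2.1 is the general criterion. It applies to all $C^{1+\gamma}$ hyperbolic Cantor sets and expanding maps. It gives equidistribution as soon as the dimension of the measure exceeds a number which records how nearly parallel two such foliations can be. The proof occupies §§3–5.

In §6 we determine when two analytic circle maps can have parallel foliations. In §7 we deduce the theorem above, the nonlinear Rudolph–Johnson theorem, and versions for Cantor sets and for generic smooth maps. We do not treat measures of zero entropy.

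The closest earlier work is that of Hochman and Shmerkin [HS], who used the scenery flow to prove normality in integer and Pisot bases; see also [Hoc], [ARW 1], [BKPW]. There the Cantor set may be nonlinear, but $T$ is piecewise linear. For nonlinear $T$, the results we know concern the Gauss map and rest on homogeneous dynamics [EFS], [SW]. The dimension form of Furstenberg's principle was proved for linear maps in [Sh] and [W]. For recent work on slices and on nonlinear convolutions, see [SU] and [ARW 2].

Several ideas are borrowed.

* Comparing leafwise measures on a Lusin set to obtain extra invariance follows Lindenstrauss [L 2] and the drift arguments of [BQ], [BR].
* That a slope parameter of zero entropy can be conditioned on cheaply is central in [W].
* Our contact functions are differences of the temporal distance functions of [Do].
* The blow-ups in §6 are in the spirit of [SS] and of Nakai's construction of local flows [N].

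## §1 Hyperbolic systems and their limit coordinates

### §1.1 Cantor sets and invariant measures

Let $I=[0,1]$. A **hyperbolic system** $S$ of class $C^{1+\gamma}$, $C^\infty$ or $C^\omega$ is a family $\varphi_0,\dots,\varphi_{p-1}$, $p\ge2$, of increasing diffeomorphisms of that class from $I$ onto subintervals with disjoint interiors. We require that the derivatives of $n$-fold compositions decay exponentially in $n$. For a word $w$, write $\varphi_w$ for the corresponding composition and $I_w=\varphi_w(I)$. Let $C$ be the attractor. When the intervals $I_i$ are disjoint, $C$ is a hyperbolic Cantor set.

Let $\Sigma=\{0,\dots,p-1\}^{\mathbb Z}$, with shift $\sigma$. A point $\underline x=(y,x)$ has **past** $y=(\dots y_{-2}y_{-1})\in\Sigma^-$ and **future** $x=(x_0x_1\dots)$. We also write $x$ for the point of $C$ which it codes, and $x_{[i,j)}$ for the word $x_i\dots x_{j-1}$.

Throughout, $\hat\mu$ is an ergodic measure on $\Sigma$ with entropy $h_\mu>0$, and $\mu$ is its image on $C$. Then $\mu$ is exact dimensional and $\dim\mu>0$ [FH]. Let $\mu^y$ be the law of $x$ given $y$, and $P(i|y)$ that of $x_0$. By the ergodic theorem,
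$$-\tfrac1n\log\mu^y[x_{[0,n)}]\to h_\mu\quad\text{a.e.}\tag{1.1}$$
In particular, almost every $\mu^y$ has no atoms.

Rescale $\varphi_{y_{-n}\dots y_{-1}}$ affinely so that it fixes 0 and 1. These maps converge to a diffeomorphism $\Phi^y$ of $I$, the **limit coordinate**, and $\Phi^y(C)$ is the limit set of [BF, §5]. Indeed, up to an additive constant,
$$\log D\Phi^y(a)=\sum_{j\ge1}\Big(\log D\varphi_{y_{-j}}(\varphi_{y_{-j+1}\dots y_{-1}}a)-\log D\varphi_{y_{-j}}(\varphi_{y_{-j+1}\dots y_{-1}}0)\Big),$$
and the series converges geometrically. So the functions $\log D\Phi^y$ are uniformly bounded, uniformly $\gamma$-Hölder, and continuous in $y$. For $C^\infty$ systems the series can be differentiated term by term, and $\Phi^y$ depends continuously on $(S,y)$ in the $C^\infty$ topology. For analytic systems it converges on a complex neighborhood of $I$.

From the definition,
$$\Phi^y\circ\varphi_i=B_{y,i}\circ\Phi^{yi},$$
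where $B_{y,i}$ is affine. Write its slope as $e^{-\tau(y,i)}$. The function $\tau$ is continuous and positive. Along an orbit put
$$\tau_n=-\log|\Phi^y(I_{x_{[0,n)}})|,$$
which is the sum of the first $n$ values of $\tau$.

### §1.2 Circle maps and frames

An **expanding map** $T$ is an orientation-preserving $C^{1+\gamma}$ map of $\mathbb R/\mathbb Z$ for which $DT^n$ grows exponentially. Let $q$ be its degree and $\nu_T$ its unique absolutely continuous invariant probability. We place a fixed point at 0, and also write $T$ for the lift fixing 0.

The branches $z\mapsto T^{-1}(z+j)$, $0\le j<q$, form a hyperbolic system with $C=I$. We denote its pasts by $v$, its limit coordinates by $\Psi^v$, and the analogue of $\tau$ by $\rho(v,j)$. Put $\rho^*=\max\rho$.

The branches are defined on all of $\mathbb R$, so each $\Psi^v$ is a diffeomorphism of $\mathbb R$. Identify $v$ with the $q$-adic integer $\sum_j v_{-j}q^{j-1}$. Write $\sim$ for equality up to an increasing affine map on the left. Then
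$$\Psi^{v+1}\sim\Psi^v(\cdot+1),\qquad \Psi^{qv}\sim\Psi^v\circ T^{-1}.\tag{1.2}$$

Let $\chi_T$ be the increasing homeomorphism of $\mathbb R$ with $\chi_T\circ T=q\chi_T$ and $\chi_T(z+1)=\chi_T(z)+1$. We call $T$ **linearizable** if $\chi_T$ is a diffeomorphism. In that case $\Psi^v=\chi_T$ for all $v$.

A **frame** is represented by a pair $(v,A)$ with $A$ increasing and affine. We think of it as the parametrization $\psi=(\Psi^v)^{-1}\circ A$. Using (1.2), we identify $(v,\psi)$ with $(v+1,\psi-1)$ and with $(qv,T\circ\psi)$.

The position and derivative of $\psi$ at 0 identify the space $M$ of frames with the suspension of the natural extension of $T$, with roof $\log DT$. This is Sullivan's solenoidal construction [Su 2], and $M$ is compact and metrizable. The affine group acts continuously on $M$ on the right, by precomposition. We write $u_s$ for translation by $s$, and $g_r$ for multiplication by $e^{-r}$.

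Each frame has exactly one representative of the form
$$\big(v,\ s\mapsto\Psi^v(z)+e^{-t}s\big),\qquad z\in[0,1),\quad 0\le t<\rho(v,d(z)),\tag{1.3}$$
where $d(z)$ is the first digit of $z$. In the coordinates $(v,z,t)$, the flow $g$ increases $t$ at unit speed. When $t$ reaches $\rho(v,d(z))$ it returns to 0, and the digit $d(z)$ passes from $z$ to the end of $v$.

## §2 Statement of the problem; contact dimension

Fix a hyperbolic system $S$ and an expanding map $T$. A **curve** is a map
$$h=(\Psi^v)^{-1}\circ A\circ\Phi^y$$
with $A$ increasing and affine. It is **normalized** if $h(I)$ meets $I$ and $e^{-\rho^*}\le DA\le1$. The normalized curves form a compact family.

Given two further pasts $\tilde y,\tilde v$, put
$$\Delta_S^{y,\tilde y}=\log\frac{D\Phi^y}{D\Phi^{\tilde y}},\qquad \Delta_T^{v,\tilde v}=\log\frac{D\Psi^v}{D\Psi^{\tilde v}}.$$
A **contact function** along $h$ is a function on $I$ of the form
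$$\Lambda=\Delta_S^{y,\tilde y}-\Delta_T^{v,\tilde v}\circ h+\text{constant}.$$
It is the logarithm of the ratio between the slope of $h$ and the slope of the curves with pasts $\tilde y,\tilde v$ and a fixed value of $DA$. It has **depth at most $k$** if $y$ and $\tilde y$ differ in one of their last $k$ letters, and so do $v$ and $\tilde v$.

**Definition.** The **contact dimension** $\operatorname{cd}(S,T)$ is the infimum of the numbers $d>0$ with the following property. For every $k$ there is a $K$ such that, for all small $\delta$ and all contact functions of depth at most $k$ along normalized curves, the set
$$\{a\in C:\ |\Lambda(a)|\le\delta^K\}$$
can be covered by $\delta^{-d}$ intervals of length $\delta$.

The criterion we will prove is this.

**Theorem 2.1.** *Let $S$ be a $C^{1+\gamma}$ hyperbolic system, $T$ a $C^{1+\gamma}$ expanding map, and $\mu$ an ergodic measure of positive entropy for $S$. Assume that either*

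*(a) $\dim\mu>\operatorname{cd}(S,T)$, or*

*(b) $S$ and $T$ are linearizable circle maps whose degrees satisfy $\log p/\log q\notin\mathbb Q$.*

*Then for every $C^1$ map $f:I\to\mathbb R$ with $Df>0$, the point $f(x)$ is $T$-normal for $\mu$-almost every $x$.*

Case (b) is Host's theorem, which the same argument gives with little extra work. For smooth systems we check (a) as follows.

**Lemma 2.2.** *Let $S,T$ be $C^\infty$. Suppose that each contact function of finite depth along a normalized curve has, at each point of $I$, a nonzero derivative of some order $\ge1$. Then $\operatorname{cd}(S,T)=0$.*

*Proof.* Fix $k$. By compactness there are $r$ and $c>0$ such that $\max_{1\le l\le r}|D^l\Lambda|\ge c$ on $I$, for all $\Lambda$ of depth at most $k$. Divide $I$ into boundedly many intervals, on each of which a single derivative satisfies $|D^l\Lambda|\ge c/2$. On such an interval, the set $\{|\Lambda|\le\varepsilon\}$ has boundedly many components, each of length $O(\varepsilon^{1/r})$. So $K=r+1$ works for every $d>0$. ∎

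## §3 The scenery process of a pair

A **state** is a point $\omega=(\underline x,\mathbf e)$ of $\Sigma\times M$. Define the homeomorphism
$$R(\underline x,\mathbf e)=(\sigma\underline x,\ \mathbf e\,B_{y,x_0}).$$
The **marked frame** of $\omega$ is $\mathbf e\,u_{\Phi^y(x)}$. The map $R$ moves it by the flow $g$ for time $\tau(y,x_0)$.

Put $\zeta=(y,\mathbf e)$, a point of $Z=\Sigma^-\times M$. This is the part of the state which does not involve the future. We write $\zeta_n$ for its value at $R^n\omega$.

An $R$-invariant probability $m$ is **adapted** if it projects to $\hat\mu$ and the law of $x$ given $\zeta$ is $\mu^y$. We write $\eta$ for the law of $\zeta$. The flow $u$ acts on $Z$ through the second factor.

**Lemma 3.1.** *If $\eta$ is $u$-invariant for every adapted measure, then the conclusion of Theorem 2.1 holds.*

*Proof.* Choose $\underline x$ according to $\hat\mu$, and put $k=\Psi^0\circ f\circ(\Phi^y)^{-1}$. Let $B_n$ be the affine map of $I$ onto $\Phi^y(I_{x_{[0,n)}})$. Let $A_n$ be the affine map agreeing with $k\circ B_n$ at 0 and 1. The frame $\mathbf e_n=(0,A_n)$ depends only on $y$ and $x_{[0,n)}$.

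Since $k$ is $C^1$, the maps $A_n^{-1}kB_n$ tend uniformly to the identity. So $\omega'_n=(\sigma^n\underline x,\mathbf e_n)$ is a pseudo-orbit of $R$ whose errors tend to 0. Almost surely, then, every limit $m$ of its empirical measures is invariant and projects to $\hat\mu$.

For $\phi$ continuous on $Z$, the variables
$$\phi(yx_{[0,n)},\mathbf e_n)\,\big(1_{\{x_n=i\}}-P(i\,|\,yx_{[0,n)})\big)$$
are bounded martingale differences, so their averages tend to 0 almost surely. Use a countable dense set of $\phi$, and approximate $P(i|\cdot)$ in $L^1(\hat\mu)$ by continuous functions. This gives $m(x_0=i\mid\zeta)=P(i|y)$. By invariance, $m$ is adapted.

Let $\mathbf q$ be the frame $(0,A)$, where $A(s)=k(b)+Dk(b)s$ and $b=\Phi^y(x)$. It is based at $f(x)$. The marked frame of $\omega'_n$ is asymptotic to $\mathbf q\,g_{\tau_n}$. So every limit of time averages along the $g$-orbit of $\mathbf q$ is proportional to
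$$\int\!\!\int_0^{\tau(y,x_0)}\delta_{\,\mathbf e\,u_{\Phi^y(x)}g_r}\,dr\,dm$$
for an adapted $m$.

Given $\underline x$, the law of $\mathbf e$ is its law given $y$, which is $u$-invariant by hypothesis. The translations form a normal subgroup of the affine group, so the displayed measure is $u$-invariant as well as $g$-invariant. By (1.3) it is the suspension of an invariant measure whose conditional measures given $v$ are absolutely continuous. That measure must be the natural extension of $\nu_T$. Thus the orbit of $\mathbf q$ is equidistributed for the suspension of $\nu_T$, and $f(x)$ is $T$-normal. ∎

Fix an adapted measure $m$. For a measure $F$ on $\mathbb R$, let $\operatorname{Tr}_sF$ and $\operatorname{Dil}_rF$ be its images under translation by $s$ and multiplication by $e^r$. We use $\propto$ for proportionality.

We recall the **leafwise measures** of $\eta$ along $u$ ([L 2, §§3–4], [EL, §6]). They form a measurable family of nonzero Radon measures $F_\zeta$ on $\mathbb R$, which describe, up to constants, the conditional measures of $\eta$ on segments of $u$-orbits. There is a set of full measure such that
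$$F_{\zeta u_s}\propto\operatorname{Tr}_{-s}F_\zeta\quad\text{whenever }\zeta\text{ and }\zeta u_s\text{ both lie in it.}\tag{3.1}$$
Moreover, $\eta$ is $u$-invariant if and only if almost every $F_\zeta$ is a multiple of Lebesgue measure.

The map $(y,\mathbf e)\mapsto(yi,\mathbf eB_{y,i})$ is injective, and carries $P(i|y)\eta$ to the restriction of $\eta$ to $\{y_{-1}=i\}$. It conjugates $u_s$ to $u_{e^{\tau(y,i)}s}$, and the density $P(i|y)$ is constant on $u$-orbits. Hence
$$F_{\zeta_n}\propto\operatorname{Dil}_{\tau_n}F_{\zeta_0}\qquad m\text{-a.e.}\tag{3.2}$$
The right side depends on the future only through the number $\tau_n$.

Call $s$ a **period** of $F$ if $\operatorname{Tr}_sF\propto F$.

**Lemma 3.2.** *If almost every $F_\zeta$ has a nonzero period, then $\eta$ is $u$-invariant.*

*Proof.* The periods form a closed subgroup of $\mathbb R$, which by (3.2) is dilated by $e^{\tau_n}\to\infty$ along orbits. Poincaré recurrence rules out a nontrivial discrete subgroup. So $F_\zeta\propto e^{b(\zeta)s}\,ds$. Now $b(\zeta_n)=e^{-\tau_n}b(\zeta_0)$, and recurrence gives $b=0$. ∎

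## §4 Entropy and pairs of pasts

For a state $\omega$, let $(v,z,t)$ be the coordinates (1.3) of its marked frame. Put
$$\xi=(y,v,t),\qquad U=\Psi^v(z)-e^{-t}\Phi^y(x),$$
$$h(a)=(\Psi^v)^{-1}\big(U+e^{-t}\Phi^y(a)\big),\qquad \kappa=\log Dh(x).$$
Thus $h$ is a normalized curve with $h(x)=z$, and $\mathbf e$ is represented by $(v,\ s\mapsto U+e^{-t}s)$. Both $t$ and $\kappa$ are bounded. As before, a subscript $n$ on $t$, $\kappa$ or $U$ denotes the value at $R^n\omega$.

The pair $(\xi,U)$ determines $\zeta$. Conversely:
$$\text{given }\zeta,\text{ the pair }(\xi,U)\text{ has boundedly many possible values.}\tag{4.1}$$
Indeed, the marked frame lies on the segment $\mathbf e\,u_{[0,1]}$. Starting from the representative (1.3) of $\mathbf e$, boundedly many identifications bring any frame of this segment to the form (1.3).

The $n$th application of $R$ reads the letter $x_n$ and a word $b_n$ of digits of $z$. This word has bounded length and may be empty. The symbols $w_n=(x_n,b_n)$ form a stationary process on a finite alphabet, with three properties.

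1. The variable $\xi$ is determined by $t_0$ and $(w_j)_{j<0}$, and $t_{n+1}-t_n$ is a function of $(w_j)_{j\le n}$.
2. There is a $c_*>0$ such that $x_{[0,n)}$ determines $x$, and the word $b_0\dots b_{n-1}$ determines $z$, up to $O(e^{-c_*n})$.
3. We have $\kappa_1-\kappa_0=\log DT^{|b_0|}(z)+\log D\varphi_{x_0}(\sigma x)$. So $\kappa_{n+1}-\kappa_n$ is a function of $(w_j)_{j\ge n}$.

We write $H$ for entropy and $\mathcal I$ for mutual information. Let $\mathcal F$ be the $\sigma$-algebra generated by $\kappa_0$ and $(w_j)_{j\ge0}$.

**Lemma 4.1.** *$\mathcal I(w_{[0,n)};\xi)=o(n)$ and $\mathcal I(w_{[-n,0)};\mathcal F)=o(n)$.*

*Proof.* Let $h(w)$ be the entropy rate of $(w_j)$. Let $\alpha_j$ be the dyadic interval of length $2^{-k}$ containing $t_j$, and let $\mathcal P_k$ be generated by $(w_j)_{j<0}$ and $(\alpha_j)_{j\le0}$.

Given $(w_j)_{j<n}$, each of $t_1,\dots,t_n$ is a known translate of $t_0$. As $t_0$ crosses $\alpha_0$, the word $\alpha_1\dots\alpha_n$ therefore takes at most $n+1$ values. The process $(w_j,\alpha_{j+1})$ has entropy rate at least $h(w)$, so
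$$n\,h(w)\le H(w_{[0,n)},\alpha_1\dots\alpha_n\mid\mathcal P_k)\le H(w_{[0,n)}\mid\mathcal P_k)+\log(n+1).$$
As $k\to\infty$, the algebras $\mathcal P_k$ increase to an algebra for which $\xi$ is measurable. Since $H(w_{[0,n)})=nh(w)+o(n)$, the first assertion follows. The second is the same argument with time reversed and $\kappa$ in place of $t$. ∎

**Lemma 4.2.** *Let $Y$ be a random variable with finitely many values, $\mathcal G$ a $\sigma$-algebra, and $\mathcal E$ a $\mathcal G$-measurable random set of values of $Y$. Suppose that $G$ is an event with $\mathbb P(G\cap\{Y\in E\})\le\theta<\frac12$ for every possible value $E$ of $\mathcal E$. Then*
$$\mathbb P(Y\in\mathcal E)\le2\,\mathbb P(G^c)+\frac{\mathcal I(Y;\mathcal G)+\log2}{\log(1/(2\theta))}.$$

*Proof.* Call a value of $Y$ good if $\mathbb P(G\mid Y)\ge\frac12$ there. The other values have total probability at most $2\mathbb P(G^c)$. Let $Q$ be the event that $Y$ is good and lies in $\mathcal E$. If $Y$ and $\mathcal G$ were independent, $Q$ would have probability at most $2\theta$. Now $\mathcal I(Y;\mathcal G)$ is the relative entropy of the true joint law with respect to the independent one. It is at least the relative entropy on the partition $\{Q,Q^c\}$, hence at least $\mathbb P(Q)\log(1/(2\theta))-\log2$. ∎

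We now construct the two pasts. For large $n$ put
$$W=\big(w_{[0,n)},\ \lfloor n\kappa_0\rfloor\big).$$
Let $\omega$ and $\tilde\omega$ be two states with law $m$, having the same value of $W$ and conditionally independent given $W$. Tildes denote the data of $\tilde\omega$. Let $\mathcal G$ be generated by $\xi$, $U$ and $\tilde\xi$.

We compare the curve $h$ of $\omega$ with the foliation determined by $\tilde\xi$, using the $\mathcal G$-measurable functions
$$V(a)=\Psi^{\tilde v}(h(a))-e^{-\tilde t}\Phi^{\tilde y}(a),\qquad \Lambda=\Delta_S^{y,\tilde y}-\Delta_T^{v,\tilde v}\circ h+\tilde t-t.$$
Differentiation gives
$$DV=e^{-\tilde t}\,D\Phi^{\tilde y}\cdot(e^{\Lambda}-1).\tag{4.2}$$
The points $(x,z)$ and $(\tilde x,\tilde z)$ are $O(e^{-c_*n})$ apart. So $\Lambda(x)$ is exponentially close to $\kappa_0-\tilde\kappa_0$, and for large $n$,
$$\tilde U=V(x)+O(e^{-c_*n}),\qquad|\Lambda(x)|\le2/n.\tag{4.3}$$

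**Lemma 4.3.**

*(i) $\mathcal I(\omega;\tilde\xi)=o(n)$ and $\mathcal I(x_{[0,n)};\mathcal G\mid y)=o(n)$.*

*(ii) There is a $k$, independent of $n$, such that $\Lambda$ has depth at most $k$ with probability at least $\frac12$.*

*(iii) Assume (a) or (b) of Theorem 2.1. For every sufficiently small $\varepsilon>0$ and all large $n$,*
$$\mathbb P\big(|\Lambda(x)|\ge e^{-\varepsilon n}\big)\ge\tfrac13.$$

*Proof.* (i) By conditional independence and Lemma 4.1,
$$\mathcal I(\omega;\tilde\xi)\le\mathcal I(W;\xi)\le\mathcal I(w_{[0,n)};\xi)+O(\log n)=o(n).$$
Since $m$ is adapted, (4.1) gives $\mathcal I(x_{[0,n)};\xi,U\mid y)=O(1)$. By the chain rule, adding $\tilde\xi$ increases this by at most $\mathcal I(\omega;\tilde\xi)$.

(ii) Let $Y=w_{[-l,0)}$. Since $W$ is $\mathcal F$-measurable, $\mathcal I(Y;\tilde\omega)=o(l)$ uniformly in $n$. We apply Lemma 4.2 twice, with the algebra generated by $\tilde\omega$.

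First, by the Shannon–McMillan theorem, outside a set of probability $o(1)$ each value of $y_{-l}\dots y_{-1}$ has probability at most $e^{-lh_\mu/2}$. So the probability that this word ends $\tilde y$ tends to 0 as $l\to\infty$.

Next consider the word $b=b_{-l}\dots b_{-1}$, which ends $v$. Fix $\zeta_{-l}$ and one of the boundedly many choices in (4.1). Then a given value of $b$ confines the point $z$ of $R^{-l}\omega$ to an interval of length $O(e^{-c_*l})$. The curves are uniformly bi-Lipschitz, so the same is true of its point $x$. For a small $c>0$, such an interval meets at most two cylinders of generation $\lfloor cl\rfloor$.

By adaptedness and (1.1), it follows that outside a set of probability $o(1)$ each value of $b$ has exponentially small probability. The past $\tilde v$ has $O(l)$ final words of the possible lengths. So the probability that $b$ ends $\tilde v$ also tends to 0.

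Fix a large $l$, and take $k$ at least $l$ and at least the greatest possible length of $b$.

(iii) In case (a), choose $\operatorname{cd}(S,T)<d<d'<\dim\mu$. Take $K$ from the definition of contact dimension, for this $d$ and the $k$ of (ii). Put $\delta=e^{-\varepsilon n/K}$. For small $\varepsilon$, cylinders of generation $n$ are shorter than $\delta$.

When $\Lambda$ has depth at most $k$, let $\mathcal E$ be the set of words of length $n$ whose cylinders contain a point of $C$ with $|\Lambda|\le\delta^K$. Otherwise let $\mathcal E$ be empty. These cylinders are covered by $\delta^{-d}$ intervals of length $3\delta$.

Let $G$ be the event $\mu(B(x,3\delta))\le\delta^{d'}$. Its probability tends to 1. By (i), and since $\mathcal I(x_{[0,n)};y)=o(n)$, we have $\mathcal I(x_{[0,n)};\mathcal G)=o(n)$. Lemma 4.2 with $\theta=\delta^{d'-d}$ gives $\mathbb P(x_{[0,n)}\in\mathcal E)\to0$. Together with (ii), this proves the claim.

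In case (b), $\Lambda=\tilde t-t$. The map $R$ rotates $t$ by $\log p$ modulo $\log q$, so $t$ is uniformly distributed. Apply Lemma 4.2 to the interval of a grid of mesh $e^{-\varepsilon n}$ containing $t$. By (i), $\mathbb P(|\tilde t-t|<e^{-\varepsilon n})\to0$. ∎

## §5 Invariance under translation

*Proof of Theorem 2.1.* By Lemmas 3.1 and 3.2, it is enough to show that for an adapted measure almost every $F_\zeta$ has a nonzero period.

Suppose not. By (3.2), the set of $\zeta$ with no nonzero period is invariant. The normalized restriction of $m$ to this set is again adapted, and (3.1) and (3.2) still hold. So we may assume that almost no $F_\zeta$ has a nonzero period.

Put $L=2/(\gamma c_*)$ and fix a small $\varepsilon>0$. By Lusin's theorem, choose a compact set $Z'\subset Z$ on which $\zeta\mapsto F_\zeta$ is vaguely continuous and no $F_\zeta$ has a nonzero period. We take $\eta(Z\setminus Z')$ very small compared with $\varepsilon$. The constants implicit in $O$ and $\asymp$ below do not depend on $n$ or $Z'$.

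**Step 1: the two sceneries agree.** Let $(\omega,\tilde\omega)$ be the pair of §4. Uniformly for $L\varepsilon n\le j\le n/2$, as $n\to\infty$,
$$\operatorname{dist}(\zeta_j,\tilde\zeta_j)\to0,\qquad \tilde\tau_j-\tau_j=\Delta_S^{y,\tilde y}(x)+o(1).\tag{5.1}$$

The second statement holds because $e^{-\tau_j}$ and $e^{-\tilde\tau_j}$ are the lengths of the same small cylinder in the coordinates $\Phi^y$ and $\Phi^{\tilde y}$.

For the first, note that at time $j$ the two states have $S$-pasts and $T$-pasts agreeing in many letters, and their points $(x,z)$ are exponentially close. Property 3 of §4 and bounded distortion give
$$\kappa_j-\tilde\kappa_j=\kappa_0-\tilde\kappa_0+o(1)=o(1).$$
Since $\kappa=-t+\log D\Phi^y(x)-\log D\Psi^v(z)$, we get $t_j-\tilde t_j\to0$, and then $U_j-\tilde U_j\to0$. So the frames have close representatives.

**Step 2: moving along the curve.** Choose an integer $i$ uniformly from $[L\varepsilon n,2L\varepsilon n]$, independently of $(\omega,\tilde\omega)$. Let $(\omega',\tilde\omega')$ be a copy of $(\omega,\tilde\omega)$, conditionally independent of it given $\mathcal G$ and $x_{[0,i)}$. The two pairs play symmetric roles, and each of the four states has law $m$.

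They share $\xi$, $U$ and $\tilde\xi$, and hence $V$ and $\Lambda$. Therefore
$$\zeta'_0=\zeta_0,\qquad\tilde\zeta'_0=\tilde\zeta_0\,u_s,\tag{5.2}$$
where, by (4.3),
$$s=e^{\tilde t}(\tilde U'-\tilde U)=e^{\tilde t}\big(V(x')-V(x)\big)+O(e^{-c_*n}).$$

We claim that with probability at least $0.9$,
$$|x'-x|\asymp e^{-\tau_i}.\tag{5.3}$$
Almost every $\mu^y$ is nonatomic. So there is a $c_1>0$ such that two independent $\mu^y$-points are at least $2c_1$ apart with probability above $0.95$, on average over $y$. Fix $l$ so that cylinders of generation $l$ are shorter than $c_1/2$. By the chain rule and Lemma 4.3(i),
$$\sum_i\mathcal I\big(x_{[i,i+l)};\mathcal G\mid y,x_{[0,i)}\big)\le l\cdot o(n).$$

By Pinsker's inequality, on average over $i$, the conditional law of $x_{[i,i+l)}$ given $\mathcal G$ and $x_{[0,i)}$ is within $o(1)$ in total variation of its law given $y$ and $x_{[0,i)}$. So $|\sigma^ix-\sigma^ix'|\ge c_1$ with probability at least $0.9$. Bounded distortion now gives (5.3).

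Let $E$ be the event that (5.3) holds and $|\Lambda(x)|\ge e^{-\varepsilon n}$. By Lemma 4.3(iii), $\mathbb P(E)>\frac15$.

By the choice of $L$, the Hölder function $\Lambda$ varies by $O(e^{-2\varepsilon n})$ on $I_{x_{[0,i)}}$. On $E$ it therefore has constant sign on this interval, and is comparable there to $\Lambda(x)$. For small $\varepsilon$, the error $O(e^{-c_*n})$ is negligible beside $e^{-\varepsilon n-\tau_i}$. So (4.2) gives, on $E$,
$$|s|\asymp|\Lambda(x)|\,e^{-\tau_i}\asymp|\Lambda(x')|\,e^{-\tau_i}.\tag{5.4}$$

**Step 3: choosing the scale.** Whenever $|\Lambda(x)|\ge e^{-2\varepsilon n}$, let $j$ be the first index with
$$\tau_j\ge\tau_i+\log\big(1/|\Lambda(x)|\big).$$
For small $\varepsilon$ we have $i\le j\le n/2$. The index $j$ depends only on $\omega$, $\tilde\omega$ and $i$. For fixed $(\omega,\tilde\omega)$, each value of $j$ comes from boundedly many $i$.

By stationarity, the probability that $j$ is defined and one of $\zeta_j,\tilde\zeta_j$ lies outside $Z'$ is therefore at most
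$$O\Big(\frac1{\varepsilon n}\Big)\sum_{l\le n}2\,\eta(Z\setminus Z')=O\big(\eta(Z\setminus Z')/\varepsilon\big).$$
Define $j'$ from the primed pair in the same way. It satisfies the same estimate.

So for every large $n$ there is a realization in $E$ for which (3.1) and (3.2) apply to all four states, and
$$\zeta_j,\ \tilde\zeta_j,\ \zeta'_{j'},\ \tilde\zeta'_{j'}\in Z'.$$

**Step 4: the limit.** For this realization put
$$r_n=\tau'_{j'}-\tau_j,\qquad\tilde r_n=\tilde\tau'_{j'}-\tilde\tau_j,\qquad s_n=e^{\tilde\tau_j}s.$$
Since $\tau'_i=\tau_i$, (5.4) shows that $r_n$ is bounded. By (5.1) and (5.4), $|s_n|\asymp1$. Since $|x-x'|\to0$, (5.1) also gives $\tilde r_n-r_n\to0$. From (3.1), (3.2) and (5.2),
$$F_{\zeta'_{j'}}\propto\operatorname{Dil}_{r_n}F_{\zeta_j},\qquad F_{\tilde\zeta'_{j'}}\propto\operatorname{Dil}_{\tilde r_n}\operatorname{Tr}_{-s_n}F_{\tilde\zeta_j}.$$

Pass to a subsequence along which $r_n\to r$ and $s_n\to s_*\ne0$. By (5.1), we may also assume that $\zeta_j$ and $\tilde\zeta_j$ tend to one point $\zeta_*\in Z'$, and that $\zeta'_{j'}$ and $\tilde\zeta'_{j'}$ tend to one point $\zeta'_*\in Z'$. The limiting measures are nonzero, so proportionality passes to the limit:
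$$\operatorname{Dil}_rF_{\zeta_*}\propto F_{\zeta'_*}\propto\operatorname{Dil}_r\operatorname{Tr}_{-s_*}F_{\zeta_*}.$$
Thus $F_{\zeta_*}$ has a nonzero period, contrary to the choice of $Z'$. ∎

## §6 Analytic maps and commensurability

In this section $S$ and $T$ are analytic expanding maps, of degrees $p$ and $q$. Curves are now analytic diffeomorphisms of $\mathbb R$.

**Definition.** $S$ and $T$ are **commensurable** if some iterates of them have lifts to finite covers of the circle which are conjugate by an analytic diffeomorphism, of either orientation.

Commensurability implies $\log p/\log q\in\mathbb Q$. It also implies that every periodic multiplier of either map is a rational power of a periodic multiplier of the other.

We will prove the following.

**Theorem 6.1.** *Suppose that a contact function with $y\ne\tilde y$ and $v\ne\tilde v$ is constant. Then either $S$ and $T$ are both linearizable, or they are commensurable.*

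By (1.2), the set of curves is invariant under integer translations on either side, and under $h\mapsto h\circ S^{-1}$ and $h\mapsto T\circ h$. Suppose that curves converge locally uniformly to a homeomorphism. Then, along any subsequence on which the pasts converge, the affine maps $A$ converge too. So the limit is a curve, and the convergence is locally $C^1$.

For a curve $h$ write $\bar h=\chi_T\circ h\circ\chi_S^{-1}$. Let $\mathcal A(S,T)$ be the set of those $\bar h$ which are affine. It is closed in the group of increasing affine maps. It is invariant under integer translations on either side, and under $B\mapsto B(\cdot/p)$ and $B\mapsto qB$.

**Lemma 6.2.** *If $\mathcal A(S,T)$ is not discrete, then $S$ is linearizable.*

*Proof.* Let $B_n\to B$ in $\mathcal A(S,T)$ with $B_n\ne B$, and let $h_n,h$ be the corresponding curves. Then $G_n=h^{-1}h_n$ tends to the identity locally in $C^1$, and $\chi_SG_n\chi_S^{-1}=B^{-1}B_n$. This affine map moves 0 or 1. After conjugating by an integer translation if necessary, it has the form $a\mapsto\alpha_na+d_n$, with $\alpha_n\to1$ and $0\ne d_n\to0$.

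Choose $j=j(n)$ with $1\le p^j|d_n|<p$. Pass to a subsequence on which $p^jd_n\to\delta$.

Put $k=\Phi^0\circ\chi_S^{-1}$ and $\lambda=DS(0)$, so that $k(pa)=\lambda k(a)$. The maps $\hat G_n=\Phi^0G_n(\Phi^0)^{-1}$ tend to the identity locally in $C^1$, and
$$k\big(\alpha_nk^{-1}(b)+p^jd_n\big)=\lambda^j\hat G_n(\lambda^{-j}b).$$
The derivative of the right side tends to 1 locally uniformly. So the limit $b\mapsto k(k^{-1}(b)+\delta)$ is a translation. That is, $k(a+\delta)-k(a)$ is constant.

By scaling, the same holds with $\delta/p^i$ in place of $\delta$, for every $i$. Hence $k$ is affine. It fixes 0 and 1, so $\chi_S=\Phi^0$. ∎

**Lemma 6.3.** *If $\Delta_S^{y,\tilde y}$ is constant on an interval for some $y\ne\tilde y$, then $S$ is linearizable.*

*Proof.* By analyticity, $\Phi^y=\Phi^{\tilde y}$ on $\mathbb R$. Using (1.2) to remove common final letters, we may assume that $e=\tilde y-y$ is not divisible by $p$. Translating by integers, which are dense in $\mathbb Z_p$, we get $\Phi^{y'+e}=\Phi^{y'}$ for every past $y'$.

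Choose integers $0\le k_n<p^n$ with $k_n-e=p^ne_n$, where $e_n\in\mathbb Z_p$. By (1.2),
$$\Phi^0\circ S^{-n}(\cdot+k_n)\sim\Phi^{k_n}=\Phi^{k_n-e}\sim\Phi^{e_n}\circ S^{-n}.$$
So $a\mapsto S^{-n}(S^na+k_n)$ is a curve for the pair $(S,S)$. In the coordinate $\chi_S$ it is translation by $k_n/p^n$. These numbers lie in $[0,1)$, and they are distinct because $p\nmid k_n$. Hence $\mathcal A(S,S)$ is not discrete, and Lemma 6.2 applies. ∎

*Proof of Theorem 6.1.* By analyticity,
$$\Delta_S^{y,\tilde y}=\Delta_T^{v,\tilde v}\circ h+\text{constant}\quad\text{on }\mathbb R.\tag{6.1}$$
If one map is linearizable, both sides are constant, and the other map is linearizable by Lemma 6.3. Assume from now on that neither is.

The variation of $\Delta_S^{y,\tilde y}$ on $[k,k+1]$ equals that of $\Delta_S^{y+k,\tilde y+k}$ on $I$. By Lemma 6.3 and compactness of $\mathbb Z_p$, it is bounded above and away from 0, uniformly in the integer $k$. The same holds for $T$. By (6.1), $h$ is therefore a quasi-isometry of $\mathbb R$. So is $\bar h$, since $\chi_S$ and $\chi_T$ are at bounded distance from the identity.

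We first zoom out along the pasts. For each $n$ choose $m$ with $p^n\le q^m<qp^n$. Take integers $k_n\equiv y\pmod{p^n}$ and $l_m\equiv v\pmod{q^m}$. By (1.2),
$$h_n(a)=T^{-m}\big(h(S^na-k_n)+l_m\big)$$
is a curve, and $\bar h_n(a)=q^{-m}\bar h(p^na-k_n)+\text{constant}$. Subtract integers so that $\bar h_n(0)\in[0,1)$. A subsequence then converges to a bi-Lipschitz homeomorphism, which is $\bar h_\infty$ for some curve $h_\infty$.

Next we zoom in at a point $a_0$ where $\bar h_\infty$ is differentiable. The maps
$$a\mapsto q^m\,\bar h_\infty\big((a+\lfloor p^na_0\rfloor)/p^n\big)$$
come from curves. After subtracting integers, a subsequence converges to an increasing affine map. So $\mathcal A(S,T)$ is not empty. By Lemma 6.2, it meets each compact set of affine maps in a finite set.

Take $B$ in it. After subtracting integers, the maps $q^mB(\cdot/p^n)$ lie in a compact set, so two of them coincide. Call their common value $B_1$. Then, for some positive integers $M_1,N_1$ and some integer $l$,
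$$q^{M_1}B_1(a)=B_1(p^{N_1}a)+l.$$
Likewise, two of the maps $B_1(\cdot+k)-\lfloor B_1(k)\rfloor$ coincide. So $B_1(\cdot+k_1)=B_1+l_1$ for some positive integers $k_1,l_1$.

The curve $\chi_T^{-1}B_1\chi_S$ therefore gives an analytic diffeomorphism from $\mathbb R/k_1\mathbb Z$ to $\mathbb R/l_1\mathbb Z$. It conjugates $S^{N_1}$ to $T^{M_1}-l$. ∎

## §7 Equidistribution and rigidity

Let us say that $(S,T)$ has the **Host property** if the following holds. For every ergodic measure $\mu$ of positive entropy for $S$, and every $C^1$ map $f:I\to\mathbb R$ with nonvanishing derivative, $f(x)$ is $T$-normal for $\mu$-almost every $x$.

Decreasing maps $f$ are handled by replacing $T$ with $z\mapsto-T(-z)$. The hypotheses below are unchanged by this replacement.

**Theorem 7.1 (equidistribution).** *Two analytic expanding maps of the circle have the Host property if and only if they are not commensurable. In particular, they have it whenever their degrees are multiplicatively independent.*

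*Proof.* Suppose they are not commensurable. If both are linearizable, their degrees are multiplicatively independent, and Theorem 2.1(b) applies. Otherwise, by Theorem 6.1, no contact function of finite depth is constant. These functions are analytic, so Lemma 2.2 gives $\operatorname{cd}(S,T)=0$, and Theorem 2.1(a) applies.

Conversely, let $h$ conjugate a lift of $S^n$ to a lift of $T^m$. Take a singular ergodic measure of positive entropy for the first lift. Its image under $h$ is singular and ergodic for the second. Project the first measure to the circle and average it under $S$, obtaining an ergodic measure $\mu$ of positive entropy. For some integer $k$, the point $h(x+k)$ is generic for a singular $T$-invariant measure, for a set of $x$ of positive $\mu$-measure. ∎

**Corollary 7.2 (rigidity).** *Let $S$ and $T$ be expanding maps with the Host property, for instance analytic maps which are not commensurable. Let $f$ be a $C^1$ diffeomorphism of the circle.*

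*(i) If $\mu$ is ergodic with positive entropy for $S$, then $f_*\mu$ is mutually singular with every singular $T$-invariant measure.*

*(ii) A singular probability measure invariant under both maps has zero entropy for $S$.*

*(iii) If a closed $S$-invariant set $X$ has positive entropy, then $f(X)$ lies in no proper closed $T$-invariant set.*

*Proof.* A singular $T$-invariant measure gives no mass to the $T$-normal points. This proves (i). For (ii), apply the Host property to the ergodic components for $S$. For (iii), $X$ carries an ergodic measure of positive entropy, and normal points have dense orbits. ∎

For Cantor sets, the criterion involves only the transition maps between limit sets.

**Theorem 7.3 (Cantor sets).** *Let $S$ be an analytic hyperbolic system and $T$ an analytic expanding map. Then $(S,T)$ has the Host property, unless there are pasts $y\ne\tilde y$ and $v\ne\tilde v$, and affine maps $A_1,A_2$, such that*
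$$\Phi^{\tilde y}\circ(\Phi^y)^{-1}=A_1\circ\Psi^{\tilde v}\circ(\Psi^v)^{-1}\circ A_2\quad\text{on }I.$$
*In particular, it has the Host property if the branches of $S$ are affine or Möbius and $T$ is not linearizable.*

*Proof.* A contact function is constant exactly when $\Psi^{\tilde v}\circ h\sim\Phi^{\tilde y}$, and this gives the displayed identity. So the first assertion follows from Lemma 2.2 and Theorem 2.1.

For Möbius branches, the left side of the identity is Möbius. An analytic diffeomorphism of $\mathbb R$ which is Möbius on an interval is affine. The identity would then make $\Delta_T^{v,\tilde v}$ constant, contrary to Lemma 6.3. ∎

This covers the middle-third set. Using the second iterate of the Gauss map, it also covers continued fraction Cantor sets with finitely many digits.

**Theorem 7.4 (smooth maps).** *For any degrees $p,q\ge2$, the pairs with the Host property contain an open dense subset of the space of pairs of $C^\infty$ expanding maps.*

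*Proof.* Consider analytic pairs $(S_0,T_0)$ such that neither map is linearizable and the two are not commensurable. These are dense. Indeed, a small analytic perturbation makes the multiplier of each map at its fixed point different from its degree, and makes that of $S_0$ multiplicatively independent of all the periodic multipliers of $T_0$. We show that every pair $(S,T)$ near such a pair has the Host property.

Call a contact function **reduced** if the following hold:

* $h(I)$ meets $I$;
* $|\log DA|\le C_0$, where $C_0$ exceeds $\max\tau+\max\rho$ for all nearby pairs;
* either $y_{-1}\ne\tilde y_{-1}$ or $v_{-1}\ne\tilde v_{-1}$.

For $(S_0,T_0)$, no reduced contact function is constant. This follows from Theorem 6.1 if both pairs of pasts are distinct, and from Lemma 6.3 otherwise. By compactness there are $r$ and $c>0$ with $\max_{1\le l\le r}|D^l\Lambda|>c$ on $I$, for all reduced $\Lambda$. By continuity of the limit coordinates, this persists for nearby pairs.

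Now take any contact function of finite depth along a normalized curve of a nearby pair, and repeat the following operation.

* If $DA\le1$ and $y_{-1}=\tilde y_{-1}$, delete that letter from both pasts. This replaces $h$ by the curve $h_-$ with $h=h_-\circ\varphi_{y_{-1}}$, and multiplies $DA$ by a value of $e^{\tau}$.
* If $DA>1$ and $v_{-1}=\tilde v_{-1}$, delete that letter from both pasts. This replaces $h$ by $T^{-1}(h+v_{-1})$, and multiplies $DA$ by a value of $e^{-\rho}$.
* Otherwise stop.

If the process never stopped, it would use each of the first two rules infinitely often. So it stops, and it does so at a reduced contact function $\Lambda_-$. The original function is $\Lambda_-\circ\varphi_w$ plus a constant, for some word $w$. It therefore has a nonzero derivative of order at most $r$ at every point. Lemma 2.2 and Theorem 2.1 apply. ∎

### Concluding remarks: the role of the hypotheses

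Analyticity cannot be weakened to $C^\infty$ in Theorem 7.1. Let $X$ be a closed invariant set of positive entropy for $S$ which misses the fixed point 0. Obtain $T$ by perturbing $S$ near 0, so that the new multiplier is independent of all the periodic multipliers of $S$. The two maps are not commensurable, but $X$ is invariant under both. Some hypothesis on the limit coordinates, such as that of Theorem 2.1, is therefore needed for smooth maps.

Positive entropy enters twice. It provides distinct pasts in Lemma 4.3, and room to move along a curve in §5. It cannot simply be dropped from Theorem 7.1, as periodic orbits show. We have not determined whether two analytic maps which are not commensurable can share a nonatomic invariant measure of zero entropy. For multiplication by 2 and 3, this is Furstenberg's original problem.
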